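# Every Artin group is residually finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Artin group of finite rank is residually finite, and in fact virtually residually $p$ for every prime $p$. We also prove that every pure Artin group of finite rank is residually torsion-free nilpotent. There is no restriction on the Coxeter matrix.

## 1. Introduction

Let $(m_{st})$ be a Coxeter matrix on a finite set $S$, with $m_{st}=\infty$ allowed. Let $W$ be its Coxeter group and $A=\langle\sigma_s: s\in S\rangle$ its Artin group. The *pure Artin group* $PA$ is the kernel of the natural map $A\to W$, $g\mapsto\bar g$.

Bigelow [Bi] and Krammer [Kr] proved that braid groups are linear. Cohen and Wales [CW], and independently Digne [Di], extended this to all $A$ with $W$ finite. For general $A$, even the most basic consequence of linearity, residual finiteness, has remained open. We prove it.

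**Theorem 1.** *Let $A$ be any Artin group of finite rank.*

*(a) For every prime $p$, some finite-index subgroup of $A$ is residually a finite $p$-group. In particular, $A$ is residually finite.*

*(b) $PA$ is residually torsion-free nilpotent.*

**Corollary 2.** *Every Artin group of finite rank is Hopfian and sofic, and its automorphism group is residually finite. Its parabolic subgroups are separable, and its pure subgroup is bi-orderable. The virtual braid groups are residually finite.*

We do not decide whether all Artin groups are linear.

### Previous results

Residual finiteness was known through linearity for finite type, for right-angled Artin groups, and for types $\tilde A_n$ and $\tilde C_n$. It was also known for even Artin groups of FC type [BMP], for certain amalgams of known examples [BJP], and for several families of two-dimensional or even Artin groups [J1, J2, JS, Me]. In October 2026 it was still recorded as unknown for affine Artin groups [HNRSV]. Part (b) was known for pure braid groups [FR], in finite type [Ma], and in special cases such as the right-angled one.

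Recent preprints of OpenAI prove the $K(\pi,1)$ conjecture [O1] and solve the word problem [O2] for all Artin groups. We use neither result. Theorem 1 gives a second solution of the word problem.

A passing remark in [RK] says that certain triangle Artin groups have simple commutator subgroup, and so are not residually finite. That remark cannot be right: the commutator subgroup is infinite and maps onto the nontrivial residually finite group $[W,W]$.

### Method and credits

The proof has three steps.

1. We make $A$ act faithfully by refactorizing sequences of unipotent elements attached to a Kac–Moody algebra (§§3–4).
2. We replace group elements by paths and take logarithmic derivatives. The map for crossing a wall then depends only on the oriented wall, and it is trivial for all but finitely many walls (§5).
3. Data of this kind can be made periodic by reducing roots modulo $n$. This gives finite quotients (§6).

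The action in step 1 is a $\mathbb Z$-indexed version of the braid action on dual Poisson–Lie groups and Stokes data [DKP, Bo]. It is a commutative analogue of the action studied in [KKOP1, KKOP2]. Following a set of roots along a word is Krammer's idea, in the form used in [CW, Pa]. The strategy of lowering a path with a height function on spherical residues, top layer first, is inspired by [O1, O2], although our heights and local arguments are different. The unfolding in §4.1 follows [Cr, Pa, HL]. The relations in step 2 are Cherednik's Yang–Baxter equations for root systems [Ch], which also appear in virtual Artin groups [BPT].

## 2. Conventions

Let $A^+\subseteq A$ be the submonoid generated by the $\sigma_s$. For $w\in W$, let $\sigma_w\in A^+$ be the lift of a reduced word. Paths and components of subsets of $A$ refer to the Cayley graph, whose edges join $g$ to $g\sigma_s$.

Let $V$ be the real vector space with basis $(\alpha_s)$ and form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. For a root $\alpha$, put $\alpha^\vee=(\alpha,\cdot)\in V^*$. Its reflection acts on $V^*$ by $s_\alpha y=y-\langle y,\alpha\rangle\alpha^\vee$. Put
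$$C=\{y\in V^*:\langle y,\alpha_s\rangle\ge0\text{ for all }s\},\qquad \Xi=\sum_s\mathbb R_{\ge0}\,\alpha_s^\vee .$$
We use the following standard facts [Bou, Ka].

- If $w=s_1\cdots s_r$ is reduced, the roots $s_1\cdots s_{k-1}\alpha_{s_k}$ are positive, and they are $\le0$ on $wC$. Also, $\ell(sw)<\ell(w)$ if and only if $\alpha_s\le0$ on $wC$.
- The Tits cone $WC$ is convex and has $C$ as a strict fundamental domain. For $y\in C$ and $w\in W$, we have $y-wy\in\Xi$.
- The stabilizer of $y\in C$ is $W_T$, where $T=\{s:\langle y,\alpha_s\rangle=0\}$. We call $T$ the *type* of every point of $Wy$.
- A point of $WC$ with finite stabilizer has a neighbourhood that meets only chambers containing that point.

Define $\rho\in C$ by $\langle\rho,\alpha_s\rangle=1$ for all $s$, and put
$$\mathcal K=\{y\in WC:\rho-wy\in\Xi\text{ for all }w\in W\}.$$
This set is convex and $W$-invariant, and $\mathcal K\cap C=C\cap(\rho-\Xi)$ is a nonempty polyhedron.

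Every point of $\mathcal K$ has finite stabilizer. Indeed, let $y=\rho-\sum c_t\alpha_t^\vee\in C$ have type $T$, with all $c_t\ge0$. Then $\sum_{t\in T}c_t(\alpha_t,\alpha_s)\ge1$ for $s\in T$. So $c_s>0$ for $s\in T$, and the symmetric matrix $(c_sc_t(\alpha_s,\alpha_t))_{s,t\in T}$ is strictly diagonally dominant. It is therefore positive definite, and $W_T$ is finite.

## 3. A connectivity theorem

Let $\Omega\subseteq A$ satisfy $\Omega A^+\subseteq\Omega$. Suppose that functions $\psi_g:V^*\to\mathbb R_{\ge0}$ are given for $g\in\Omega$, with the following properties. In (H1)–(H3), $g\in\Omega$ and $s\in S$ are arbitrary, and $\alpha=\bar g\alpha_s$.

- **(H0)** There is a finite set $E$ of positive multiples of simple roots such that, for every $g\in\Omega$,
$$\psi_g(y)=\max_{v\in P_g}\langle y,\bar gv\rangle,$$
where $P_g$ is a finite subset of the additive monoid generated by $E$, and $0\in P_g$.
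- **(H1)** If $\langle y,\alpha\rangle\le0$, then $\psi_{g\sigma_s}(y)=\psi_g(y)$.
- **(H2)** If $\langle y,\alpha\rangle\ge0$, then $\psi_{g\sigma_s}(s_\alpha y)\le\psi_{g\sigma_s}(y)$.
- **(H3)** For all $y$, $\psi_g(y)\le\max\{\psi_{g\sigma_s}(y),\langle y,\alpha\rangle\}$.
- **(H4)** If $g\sigma_s^{-1}$ and $g\sigma_t^{-1}$ lie in $\Omega$, then $g\sigma_w^{-1}\in\Omega$ for all $w\in W_{\{s,t\}}$.

Put $\Omega^\circ=\{g\in\Omega:\psi_g=0\}$.

**Theorem 3.** *If two elements of $\Omega^\circ$ are joined by a path in $\Omega$, they are joined by a path in $\Omega^\circ$.*

### 3.1. Heights

Each $\psi_g$ is convex. Applying (H1) along a reduced word gives
$$\psi_{g\sigma_w}=\psi_g\quad\text{on }\bar gwC.\tag{1}$$
By (H0), $\psi_g=0$ as soon as $\psi_g$ vanishes on $\bar gC$. Hence $\Omega^\circ A^+\subseteq\Omega^\circ$. Define the *height* of $g$ by
$$H(g)=\inf_{y\in\mathcal K}\psi_g(y).$$

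**Lemma 4.** *The infimum is attained, the set of all heights is well ordered, and $H(g\sigma_s)\ge H(g)$.*

*Proof.* For a finite set $P$ as in (H0), put
$$\operatorname{val}(P)=\min_{y\in\mathcal K\cap C}\ \max_{v\in P}\,\langle y,v\rangle .$$
This is a feasible linear program that is bounded below, so the minimum exists.

Represent each $P$ by a finite subset of $\mathbb N^E$. By the lemmas of Dickson and Higman [Hi], every infinite sequence of finite subsets of $\mathbb N^E$ has terms $P_i,P_j$, with $i<j$, such that each element of $P_i$ is coordinatewise at most some element of $P_j$. Then $\operatorname{val}(P_i)\le\operatorname{val}(P_j)$. So the values of $\operatorname{val}$ form a well-ordered set.

By (1), $H(g)=\inf_w\operatorname{val}(P_{g\sigma_w})$, which proves the first two claims. For the last, (H2) shows that $\psi_{g\sigma_s}$ attains its minimum at a point where $\bar g\alpha_s\le0$. There it equals $\psi_g$. ∎

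### 3.2. Residues

Let $y\in\mathcal K$ have type $T$. A *$y$-residue* is a component of $\{h\in\Omega:y\in\bar hC\}$. Its edges have labels in $T$, and it is closed under right multiplication by the monoid $A_T^+$ generated by the $\sigma_t$, $t\in T$. By (H1), $\psi_h(y)$ is constant on it.

For $g\in\Omega$, the elements $w$ with $y\in\bar gwC$ form a coset of $W_T$. If $w_1$ is the shortest of them, all the corresponding $g\sigma_w$ lie in $g\sigma_{w_1}A_T^+$. So they lie in a single $y$-residue, which we denote by $R(g,y)$. It has two properties.

- **(R1)** If $\langle y,\bar g\alpha_s\rangle\le0$, then $R(g\sigma_s,y)=R(g,y)$.
- **(R2)** If $y\in\mathcal K$ is close enough to $y_0\in\mathcal K$, then $R(g,y)\subseteq R(g,y_0)$.

For (R1), choose a chamber $\bar gwC$ containing $y$ on which $\bar g\alpha_s\le0$. Then $g\sigma_w=(g\sigma_s)\sigma_{sw}$. Property (R2) holds because every chamber containing $y$ contains $y_0$.

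**Lemma 5.** *Let $R$ be a $y$-residue, where $y$ has type $T$. Any two elements of $R$ lie in $bA_T^+$ for some $b\in R$.*

*Proof.* Since $W_T$ is finite, the Artin monoid of type $T$ is cancellative, and any two of its elements $x,x'$ have a least common left multiple $x\vee x'$ [BS]. We claim that
$$hx^{-1},\,hx'^{-1}\in\Omega\quad\Longrightarrow\quad h(x\vee x')^{-1}\in\Omega .$$

Use induction on the length of $x\vee x'$. We may assume $x,x'\ne1$. If both end in the same letter $\sigma_s$, cancel it and replace $h$ by $h\sigma_s^{-1}$. Otherwise they end in $\sigma_s$ and $\sigma_t$ respectively. Put $\delta=\sigma_s\vee\sigma_t$. Then $h\delta^{-1}\in\Omega$ by (H4). Apply the previous case to $(x,\delta)$ and then to $(x\vee\delta,x')$. As $x\vee\delta\vee x'=x\vee x'$, the claim follows.

Now follow a path in $R$, keeping a common lower bound $b$ for the vertices visited. A step from $h=bx$ to $h\sigma_t$ requires no change. For a step to $h\sigma_t^{-1}$, replace $b$ by $h(x\vee\sigma_t)^{-1}$. ∎

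### 3.3. The local argument

Fix $c>0$, and put
$$\Omega_c^-=\{g\in\Omega:H(g)<c\},\qquad Z_g=\{y\in\mathcal K:\psi_g(y)\le c\}.$$
Each $Z_g$ is convex. Call $y\in Z_g$ *good for $g$* if $R(g,y)$ meets $\Omega_c^-$.

**Lemma 6.** *If $H(g)<c$ and $y\in Z_g$, then $R(g,y)$ meets the component of $g$ in $\Omega_c^-$.*

*Proof.* By convexity, there are points $y'\in\mathcal K$ arbitrarily close to $y$ with $\psi_g(y')<c$. Take one so close that a chamber $\bar gwC$ containing $y'$ also contains $y$. By (H1), the value at $y'$ stays constant along a reduced word from $g$ to $g\sigma_w$. So this path lies in $\Omega_c^-$, and it ends in $R(g,y)$. ∎

**Lemma 7.** *For every $g\in\Omega$, either all points of $Z_g$ are good for $g$, or none is.*

*Proof.* By (R2), the good points form a closed subset of $Z_g$. It remains to show that if $y_0$ is good, then so are all nearby points of $Z_g$. We prove this for all $g$ at once, by induction on the order of the stabilizer $W_0$ of $y_0$. Let $T$ be the type of $y_0$, and let $L_0\subseteq V^*$ be the fixed space of $W_0$.

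*Reduction.* Let $w_1$ be the shortest element with $y_0\in\bar gw_1C$. The roots crossed from $g$ to $g\sigma_{w_1}$ are strictly negative at $y_0$, and hence near $y_0$. By (H1) and (R1), we may replace $g$ by $g\sigma_{w_1}$, so that $g\in R(g,y_0)$. Lemmas 4 and 5 now give $b\in R(g,y_0)$ with $H(b)<c$ and $g\in bA_T^+$.

Choose a small convex open $W_0$-invariant neighbourhood $B$ of $y_0$. We require that every chamber meeting $B$ contain $y_0$, and that $|\langle y,\alpha\rangle|<c$ for all $y\in B$ and all roots $\alpha$ of $W_0$. Write $Z(h)=Z_h\cap B$. For $h\in bA_T^+$, $s\in T$ and $\alpha=\bar h\alpha_s$, the axioms and (R1) give the following.

- (i) On the half-space $\alpha\le0$, the sets $Z(h\sigma_s)$ and $Z(h)$ agree, and so do their good points.
- (ii) If $y\in Z(h\sigma_s)$ and $\langle y,\alpha\rangle>0$, then $s_\alpha y\in Z(h\sigma_s)$.
- (iii) $Z(h\sigma_s)\subseteq Z(h)$.

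We show that every point of $Z(h)$ is good for $h$, by a second induction on the length of a positive word in $T$ leading from $b$ to $h$.

Let $y\in Z(h)$. By Lemma 6 we may assume $H(h)=c$, so the word is nonempty. Let its last letter be $\sigma_s$, and put $h_k=h\sigma_s^{-k}$ and $\alpha=\bar h_1\alpha_s$. If $\langle y,\alpha\rangle\le0$, then $y$ is good by (i). So assume $\langle y,\alpha\rangle>0$. By (ii) and (i), the point $y'=s_\alpha y$ lies in $Z(h)$ and is good. Put $L=L_0+\mathbb R\alpha^\vee$.

*Case 1: $Z(h)\not\subseteq L$.* The image of $Z(h)$ in $V^*/L_0$ then spans a space of dimension at least two. So $Z(h)\setminus L_0$ is connected: two points with independent images are joined by a segment avoiding $L_0$, and two points with dependent images can both be joined to a third.

Points of $B\setminus L_0$ have stabilizers properly contained in $W_0$. By the first induction and closedness, goodness is locally constant on $Z(h)\setminus L_0$. This set contains $y$ and $y'$, so $y$ is good.

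*Case 2: $Z(h)\subseteq L$.* Suppose the word ends in exactly $n$ copies of $\sigma_s$. We claim that, for $0\le k\le n$,
$$y,y'\in Z(h_k)\subseteq L\qquad\text{and}\qquad H(h_k)=c.$$
This holds for $k=0$. Suppose it holds for some $k<n$. By (iii), $y,y'\in Z(h_{k+1})$. The functions $\psi_{h_k}$ and $\psi_{h_{k+1}}$ agree on one side of the hyperplane $\alpha=0$, hence near one of the points $y,y'$. That point is a local minimum of $\psi_{h_{k+1}}$ on $\mathcal K$, with value $c$, and near it $Z(h_{k+1})$ is contained in $L$. Convexity gives the claim for $k+1$.

In particular $h_n\ne b$. So the word continues backwards as $h_n=h'\sigma_t$, with $t\ne s$. Put $\gamma=\bar h'\alpha_t$, so that $(\alpha,\gamma)=\pm(\alpha_s,\alpha_t)$. Write $y=y_1+\kappa\alpha^\vee$ with $y_1\in L_0$ and $\kappa>0$. Then $y'=y_1-\kappa\alpha^\vee$, and
$$\langle y,\gamma\rangle=-\langle y',\gamma\rangle=\kappa(\alpha,\gamma).$$

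Suppose $m_{st}>2$. Then $\gamma$ is positive at one of $y,y'$, and (ii) puts the $s_\gamma$-image of that point in $Z(h_n)\subseteq L$. Hence $\gamma^\vee\in L$, so some vector $\gamma-\kappa'\alpha$ is orthogonal to both $\alpha$ and $\gamma$. This is impossible, because $\alpha$ and $\gamma$ span a positive definite plane.

Therefore $m_{st}=2$ and $\langle y,\gamma\rangle=0$. Now $h=(h'\sigma_s^n)\sigma_t$, and this last step crosses the root $\gamma$. By (i) and the second induction, $y$ is good. ∎

### 3.4. Proof of Theorem 3

Extend the notation to $c=0$ by defining $Z_g$ as before and putting $\Omega_0^-=\Omega^\circ$. Fix $c\ge0$, an element $g$ with $H(g)\le c$, and $y\in Z_g$. We claim that $R(g,y)$ meets at most one component of $\Omega_c^-$, and exactly one if $c=0$.

For $c>0$ this follows from Lemmas 4 and 5. For $c=0$, let $T$ be the type of $y$, let $w_T$ be the longest element of $W_T$, and put $\delta=\sigma_{w_T}$. If $h\in R(g,y)$, then $\psi_h(y)=0$, so $P_h$ lies in the cone spanned by the $\alpha_t$, $t\in T$. Thus $\psi_h$ vanishes on $\bar hw_TC$, and $h\delta\in\Omega^\circ$ by (1). Conjugation by $\delta$ permutes the $\sigma_t$, $t\in T$, so $R(g,y)\delta$ is a connected subset of $\Omega^\circ$. Each $h\in R(g,y)\cap\Omega^\circ$ is joined to $h\delta$ in $\Omega^\circ$. This proves the claim.

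Let $\lambda(g,y)$ be the component of $\Omega_c^-$ that meets $R(g,y)$, or $\varnothing$ if there is none. By Lemma 7 and the claim, $\lambda(g,\cdot)$ is either always or never $\varnothing$ on $Z_g$. By (R2) it is then locally constant, hence constant. Write $\lambda(g)$ for its value.

If $g\in\Omega_c^-$, then $\lambda(g)$ is the component of $g$. This follows from Lemma 6 when $c>0$, and from $\Omega^\circ A^+\subseteq\Omega^\circ$ when $c=0$.

If $H(g\sigma_s)\le c$, then (H2) gives $y\in Z_{g\sigma_s}$ with $\langle y,\bar g\alpha_s\rangle\le0$. By (H1) and (R1), $\lambda(g\sigma_s)=\lambda(g)$. So two elements of $\Omega_c^-$ that are joined in $\{H\le c\}$ are joined in $\Omega_c^-$.

Finally, among the paths in $\Omega$ joining the two given elements, choose one whose largest height $c$ is least. This is possible by Lemma 4. The elements are then joined in $\Omega_c^-$. If $c>0$, this contradicts the choice of $c$. Hence $c=0$, and they are joined in $\Omega^\circ$. ∎

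## 4. A faithful action

### 4.1. Unfolding

Let $J=\prod_e\{1,\dots,m_e-1\}$, where $e$ runs over the two-element subsets of $S$ with $m_e<\infty$. Put $I=S\times J$ and $I_s=\{s\}\times J$. Let $\Lambda$ be the lattice with basis $(\varepsilon_i)_{i\in I}$. Give it the symmetric form with $(\varepsilon_i,\varepsilon_i)=2$, with distinct basis vectors indexed by one $I_s$ orthogonal, and, for $e=\{s,t\}$,
$$(\varepsilon_{(s,a)},\varepsilon_{(t,b)})=\begin{cases}-1&\text{if } m_e<\infty,\ |a_e-b_e|=1,\text{ and } a,b\text{ agree elsewhere},\\-2&\text{if }m_e=\infty\text{ and }a=b,\\0&\text{otherwise.}\end{cases}$$
The Gram matrix is a symmetric generalized Cartan matrix. Let $\tilde W=\langle r_i\rangle\subseteq GL(\Lambda)$ be its Weyl group and $\tilde A=\langle\tilde\sigma_i\rangle$ its Artin group.

Put $d_a=\prod_e\sin(\pi a_e/m_e)\in(0,1]$, and define $\operatorname{pr}:\Lambda\to V$ by $\varepsilon_{(s,a)}\mapsto d_a\alpha_s$. Let $\tilde s=\prod_{i\in I_s}r_i$. The identity $\sin(k-1)\theta+\sin(k+1)\theta=2\cos\theta\sin k\theta$ gives
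$$\operatorname{pr}\circ\tilde s=s\circ\operatorname{pr}.$$

The sign of a root of $\tilde W$ can be read from its image under $\operatorname{pr}$. So a word that is trivial in $W$ unfolds to an element preserving the positive roots, which is therefore trivial. Hence $s\mapsto\tilde s$ defines a homomorphism $W\to\tilde W$. It is injective because $\operatorname{pr}(\Lambda)$ spans $V$, and we regard it as an inclusion.

A reduced word unfolds to a reduced word, since the successive roots crossed project to positive vectors. Consequently $\sigma_s\mapsto\prod_{i\in I_s}\tilde\sigma_i$ defines a homomorphism $\iota:A\to\tilde A$.

Let $\mathfrak g$ be the Kac–Moody algebra over $\mathbb Q$ of this matrix, with root set $\Delta=\Delta_+\sqcup-\Delta_+\subset\Lambda$. We use the following facts [Ka, Chapters 1 and 3].

- The positive part of $\mathfrak g$ is generated by the $\mathfrak g_{\varepsilon_i}$.
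- Each $w\in\tilde W$ lifts to an automorphism taking $\mathfrak g_\beta$ to $\mathfrak g_{w\beta}$, and $r_i$ permutes $\Delta_+\setminus\{\varepsilon_i\}$.
- If $\gamma$ is a real root and $(\beta,\gamma)=-n<0$, then
$$(\operatorname{ad}\mathfrak g_{-\gamma})^n\,\mathfrak g_{\beta+n\gamma}=\mathfrak g_\beta.\tag{2}$$

### 4.2. Transport systems

Put $\Delta_w=w\Delta_+$. Say that $v$ is *between* $w$ and $v'$ if $\Delta_w\cap\Delta_{v'}\subseteq\Delta_v$. In that case there is a partition with
$$\Delta_w=\Psi_1\sqcup\Psi_2\sqcup\Psi_3,\qquad\Delta_v=-\Psi_1\sqcup\Psi_2\sqcup\Psi_3,\qquad\Delta_{v'}=-\Psi_1\sqcup-\Psi_2\sqcup\Psi_3.\tag{3}$$

A *transport system* is a family of sets $X_w$, $w\in\tilde W$, with bijections $\mu_{w,v}:X_w\to X_v$ such that $\mu_{v,v'}\mu_{w,v}=\mu_{w,v'}$ whenever $v$ is between $w$ and $v'$. The composite along a reduced word then depends only on its endpoints, so the braid relations hold. Thus there are unique bijections $\mu_g:X_1\to X_{\bar g}$, for $g\in\tilde A$, with
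$$\mu_1=\mathrm{id},\qquad\mu_{g\tilde\sigma_i}=\mu_{\bar g,\bar gr_i}\circ\mu_g.$$
For $g\in A$ we write $\mu_g$ for $\mu_{\iota(g)}$.

Call $\Psi\subseteq\Delta\cup\{0\}$ *closed* if $(\Psi+\Psi)\cap(\Delta\cup\{0\})\subseteq\Psi$. For a closed subset $\Psi$ of some $\pm\Delta_w$, let $N(\Psi)=\exp\prod_{\beta\in\Psi}\mathfrak g_\beta$, with the Campbell–Hausdorff product. A homogeneous basis gives coordinates on $N(\Psi)$. A function is *polynomial* if it is a polynomial in finitely many coordinates, and a map is polynomial if each of its coordinates is. If $\Psi=\Psi'\sqcup\Psi''$ with both parts closed, multiplication $N(\Psi')\times N(\Psi'')\to N(\Psi)$ is a polynomial bijection with polynomial inverse. This follows by solving successively in the height of the roots.

Now put
$$X_w=\prod_{k\in\mathbb Z}N\big((-1)^k\Delta_w\big).$$
For $u=(u_k)\in X_w$ and $v\in\tilde W$, factor
$$u_k=a_kb_k,\qquad a_k\in N\big((-1)^k(\Delta_w\setminus\Delta_v)\big),\quad b_k\in N\big((-1)^k(\Delta_w\cap\Delta_v)\big),$$
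and define
$$\mu_{w,v}(u)_k=b_k\,a_{k+1}.\tag{4}$$
Since $-(\Delta_w\setminus\Delta_v)=\Delta_v\setminus\Delta_w$, this is a polynomial bijection $X_w\to X_v$ with polynomial inverse.

In the situation (3), factor $u_k=x_kx'_kx''_k$ according to $\Psi_1,\Psi_2,\Psi_3$. Both $\mu_{v,v'}\mu_{w,v}$ and $\mu_{w,v'}$ send $u$ to $(x''_kx_{k+1}x'_{k+1})_k$. So (4) is a transport system.

### 4.3. Faithfulness

Let $F:X_1\to\mathbb Q^I$ record the components of $\log u_0$ in the simple root spaces. For $g\in A$, put $F_g=F\circ\mu_g^{-1}$, a polynomial map on $X_{\bar g}$. For $K\in\mathbb Z$, put
$$\Omega(K)=\{g\in A:F_g\text{ does not depend on any }u_k\text{ with }k>K\}.$$
These sets increase with $K$, and their union is $A$.

**Proposition 8.** *The set $\Omega=\Omega(K)$ satisfies $\Omega A^+\subseteq\Omega$ and carries functions $\psi_g$ satisfying (H0)–(H4), with $\Omega^\circ=\Omega(K-1)$.*

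*Proof.* We take $K$ even. For odd $K$, replace each $\mathfrak g_\beta$ by $\mathfrak g_{-\beta}$ throughout.

For $\beta\in\Delta_{\bar g}$, let $Y\in\mathfrak g_\beta$ act on polynomial functions on $X_{\bar g}$ by differentiating along $u_K\mapsto u_K\exp(\epsilon Y)$ at $\epsilon=0$. This is a Lie algebra action. For $g\in\Omega$, define
$$\Sigma(g)=\{\beta\in\Delta_{\bar g}:\mathfrak g_\beta F_g\ne0\},\qquad \psi_g(y)=\max_{\beta\in\Sigma(g)\cup\{0\}}\langle y,\operatorname{pr}\beta\rangle .$$
Right multiplication by $\exp\mathfrak g_\beta$ does not change the coordinates of smaller height relative to $\Delta_{\bar g}$. So $\Sigma(g)$ is finite, and (H0) holds with $E=\{d_a\alpha_s\}$. Moreover, $\psi_g=0$ exactly when $\Sigma(g)$ is empty, that is, when $g\in\Omega(K-1)$.

*Descents.* Let $g\in A$, $w\in W$ and $g'=g\sigma_w$, so that $\mu_{g'}=\mu_{\bar g,\bar g'}\mu_g$. In the variables $a_k,b_k$ of (4), $F_g$ and $F_{g'}$ are the same function $f$. We have $g\in\Omega$ exactly when $f$ depends only on the $a_k,b_k$ with $k\le K$. We have $g'\in\Omega$ exactly when $f$ depends only on these and on $a_{K+1}$. The $K$-th entry for $g'$ is $b_Ka_{K+1}$, so
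$$g\in\Omega\iff g'\in\Omega\ \text{ and }\ \Sigma(g')\cap(\Delta_{\bar g'}\setminus\Delta_{\bar g})=\varnothing.\tag{5}$$
In particular $\Omega A^+\subseteq\Omega$.

Suppose $g'\sigma_s^{-1}$ and $g'\sigma_t^{-1}$ lie in $\Omega$. By (5), $F_{g'}$ is annihilated by the root spaces of $\bar g'\varepsilon_i$ for $i\in I_s\cup I_t$. It is then annihilated by the subalgebra they generate, so $\Sigma(g')$ contains no root in the span of these roots. For $w\in W_{\{s,t\}}$ and $g=g'\sigma_w^{-1}$, the set $\Delta_{\bar g'}\setminus\Delta_{\bar g}$ lies in that span. So (5) gives (H4).

*One step.* Let $g\in\Omega$, $g'=g\sigma_s$ and $\alpha=\bar g\alpha_s$. The roots $\gamma_i=\bar g\varepsilon_i$, $i\in I_s$, are pairwise orthogonal, and each $\operatorname{pr}\gamma_i$ lies in $(0,1]\,\alpha$. Put
$$\Theta=\Delta_{\bar g}\cap\Delta_{\bar g'}=\Delta_{\bar g}\setminus\{\gamma_i\}_i,\qquad\mathfrak u=\bigoplus_{\beta\in\Theta}\mathfrak g_\beta .$$
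The spaces $\mathfrak g_{\pm\gamma_i}$ normalize $\mathfrak u$, and $\Sigma(g')\subseteq\Theta$ by (5).

Let $\mathfrak u$ act on $f$ by right differentiation in the variable $b_K$, and let $\mathfrak d\subseteq\mathfrak u$ be the annihilator of $f$. Since the $K$-th entry for $g$ is $a_Kb_K$, for $\beta\in\Theta$ we have
$$\beta\notin\Sigma(g)\iff\mathfrak g_\beta\subseteq\mathfrak d.$$
For $g'$ we use $b_Ka\exp Y=b_K\exp(\operatorname{Ad}(a)Y)\,a$, where $a=a_{K+1}$ is a variable on which $f$ does not depend. This gives
$$\beta\notin\Sigma(g')\iff\mathfrak g_\beta\subseteq\mathfrak d',\qquad \mathfrak d'=\{Y\in\mathfrak u:\operatorname{Ad}(a)Y\in\mathfrak d\text{ for all }a\in N(\{-\gamma_i\}_i)\}.$$
The space $\mathfrak d'$ lies in $\mathfrak d$ and is stable under every $\operatorname{ad}\mathfrak g_{-\gamma_i}$. We obtain three statements, the last by (2).

- (a) $\Sigma(g)\subseteq\Sigma(g')\cup\{\gamma_i\}_i$.
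- (b) $\Sigma(g')\subseteq\Sigma(g)+\sum_i\mathbb Z_{\ge0}\gamma_i$.
- (c) If $\beta\in\Sigma(g')$ and $(\beta,\gamma_i)<0$, then $\beta-(\beta,\gamma_i)\gamma_i\in\Sigma(g')$.

Statements (a) and (b) give (H1), and (a) gives (H3). For (H2), let $\beta\in\Sigma(g')$. By (c) and orthogonality, the root
$$\beta^+=\beta+\sum_i\max\{0,-(\beta,\gamma_i)\}\,\gamma_i$$
lies in $\Sigma(g')$. If $\langle y,\alpha\rangle\ge0$, then
$$\langle s_\alpha y,\operatorname{pr}\beta\rangle=\Big\langle y,\operatorname{pr}\Big(\beta-\sum_i(\beta,\gamma_i)\gamma_i\Big)\Big\rangle\le\langle y,\operatorname{pr}\beta^+\rangle .$$
This proves (H2). ∎

**Theorem 9.** *We have $\Omega(0)=A^+$. If $g\in PA$ and $\mu_g=\mathrm{id}$, then $g=1$.*

*Proof.* Any path in $A$ lies in some $\Omega(K)$. Applying Theorem 3 for $K,K-1,\dots,1$ shows that $\Omega(0)$ is connected. It contains $1$, and hence $A^+$. So it suffices to prove that
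$$h\in A^+\ \text{ and }\ h\sigma_s^{-1}\in\Omega(0)\quad\Longrightarrow\quad h\sigma_s^{-1}\in A^+.$$

Use induction on the exponent sum of $h$. For $K=0$, the set $\Sigma(1)$ contains every $\varepsilon_i$, so $\sigma_s^{-1}\notin\Omega(0)$ by (5). This settles $h=1$.

Otherwise $h\sigma_t^{-1}\in A^+$ for some $t$, and we may assume $t\ne s$. By (H4), the first $m_{st}$ terms of
$$h\sigma_t^{-1},\quad h\sigma_t^{-1}\sigma_s^{-1},\quad h\sigma_t^{-1}\sigma_s^{-1}\sigma_t^{-1},\ \dots$$
lie in $\Omega(0)$. By induction, each in turn lies in $A^+$. Exponent sums on $A^+$ are nonnegative, so $m_{st}<\infty$. The braid relation now gives $h\sigma_s^{-1}\in A^+$.

If $g\in PA$ and $\mu_g=\mathrm{id}$, then $F_g=F_{g^{-1}}=F$. So $g$ and $g^{-1}$ both lie in $A^+$, and exponent sums force $g=1$. ∎

## 5. Making wall-crossing depend only on the wall

Let $\Gamma$ be a group. A *Yang–Baxter family* in $\Gamma$ is a family $(R_\gamma)$, indexed by the real roots of $\Delta$, such that
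$$\begin{aligned}R_\beta R_\gamma&=R_\gamma R_\beta&&\text{if }(\beta,\gamma)=0,\\ R_\beta R_{\beta+\gamma}R_\gamma&=R_\gamma R_{\beta+\gamma}R_\beta&&\text{if }(\beta,\gamma)=-1.\end{aligned}\tag{6}$$
Such a family determines a map $R:\tilde A\to\Gamma$ by $R(1)=1$ and $R(h\tilde\sigma_i)=R_{\bar h\varepsilon_i}R(h)$. On the pure subgroup, $R$ is an antihomomorphism.

**Theorem 10.** *Let $g\in\tilde A$ satisfy $\bar g=1$ and $\mu_g\ne\mathrm{id}$. There is a Yang–Baxter family in a finitely generated torsion-free nilpotent group such that $R(g)\ne1$ and $R_\gamma=1$ for all but finitely many $\gamma$.*

*Proof.* **Step 1: conjugation in a nilpotent group.** Let $\mathfrak l$ be a finite-dimensional nilpotent $\Lambda$-graded Lie algebra over $\mathbb Q$ whose weights lie in $\Delta\cup\{0\}$. Put $G=\exp\mathfrak l$. A closed set $\Psi$ defines a subgroup $G(\Psi)$. Put $B_w=G(-\Delta_w\cup\{0\})$.

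The terms $\mathfrak l=\mathfrak l^1\supseteq\mathfrak l^2\supseteq\cdots$ of the lower central series are graded. Solving successively along this series shows that any ordered partition of $\Delta\cup\{0\}$ into closed sets gives a unique factorization in $G$, with factors depending polynomially on the element. In particular, given $w$ and $v$, each $M\in G$ factors as
$$M=a\,b\,a'\,b',\qquad a\in G(\Delta_w\setminus\Delta_v),\quad b\in G(\Delta_w\cap\Delta_v),\quad a'\in G(\Delta_v\setminus\Delta_w),\quad b'\in B_w\cap B_v .$$
Define
$$a_{w,v}(M)=a,\qquad\nu_{w,v}(M)=a^{-1}Ma=(ba')(b'a).$$
The four factors can be recovered from $\nu_{w,v}(M)$, so $\nu_{w,v}$ is a bijection of $G$.

In the situation (3), write $b=b_2b_3$ with $b_j\in G(\Psi_j)$. Then $b_3a'\in G(\Delta_v\cap\Delta_{v'})$ and $b'a\in B_v$. Hence
$$a_{w,v'}(M)=ab_2=a_{w,v}(M)\cdot a_{v,v'}(\nu_{w,v}M).\tag{7}$$
So $\nu$ is a transport system in which every set is $G$.

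**Step 2: choosing $\mathfrak l$ so that $\nu_g\ne\mathrm{id}$.** The maps (4) make sense over any commutative $\mathbb Q$-algebra. Some coordinate of $\mu_g(u)$ differs, as a polynomial, from the same coordinate of $u$. Choose a rational point with finitely many nonzero coordinates at which they differ, and multiply all its coordinates by an indeterminate $z$. For $N$ large, we obtain a sequence $u$ with coordinates in $\mathfrak m=z\mathbb Q[z]/(z^N)$, and an index $k$, such that $\mu_g(u)_k\ne u_k$.

This inequality involves only finitely many entries of $u$. By interpolation, choose $Y_\pm(x)\in\bigoplus_{\beta\in\pm\Delta_+}\mathfrak g_\beta\otimes\mathfrak m[x]$ such that
$$\exp Y_+(n)=u_{2n},\qquad\exp Y_-(n)=u_{2n+1}$$
for all those entries. Let $\partial=d/dx$ have weight $0$. Let $\mathfrak l$ be the subalgebra of $(\mathfrak g\otimes\mathfrak m[x])\rtimes\mathbb Q\partial$ generated by $\partial$ and the homogeneous components of $Y_\pm$. It is graded. It is finite-dimensional and nilpotent, because $\mathfrak m$ is nilpotent and $\partial$ lowers the degree in $x$.

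Put $\varphi=\exp\partial$, so that $\varphi\,a(x)\varphi^{-1}=a(x+1)$. To an element
$$M=U(x)\,U'(x)\,\varphi,\qquad U\in G(\Delta_w),\quad U'\in G(-\Delta_w),$$
attach the sequence whose entries at $2n$ and $2n+1$ are $U(n)$ and $U'(n)$. Write $U=ab$ and $U'=a'b''$, so that $b'=b''\varphi$ in the notation of Step 1. Then
$$\nu_{w,v}(M)=\big(b(x)a'(x)\big)\big(b''(x)a(x+1)\big)\varphi .$$
On the attached sequences this is exactly (4). Therefore $\nu_g$ moves the element $\exp(Y_+)\exp(Y_-)\varphi$.

**Step 3: paths and their derivatives.** Let $t$ be an indeterminate, and put
$$\mathfrak p=\bigoplus_{r\ge1}t^r\,\mathfrak l^r\subseteq\mathfrak l[t],\qquad\hat G=\exp\mathfrak p .$$
The Lie algebra $\mathfrak p$ is finite-dimensional, nilpotent and $\Lambda$-graded, and $G$ normalizes it. Evaluation at $t=1$ maps $\hat G$ onto $G$. For $M\in\hat G$, define
$$\hat\nu_{w,v}(M)=a^{-1}Ma,\qquad a=a_{w,v}(M(1)).$$
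By Step 1 and (7), this is a transport system. It lifts $\nu$, so $\hat\nu_g\ne\mathrm{id}$.

Let $D=t\,d/dt$. Factor $M=M_+M_-$ with $M_+\in\hat G(\Delta_w)$ and $M_-\in\hat G(-\Delta_w\cup\{0\})$. Using the usual logarithmic derivatives, put
$$j_w(M)=M_+^{-1}DM_++(DM_-)M_-^{-1}=\operatorname{Ad}(M_+^{-1})\big((DM)M^{-1}\big)\in\mathfrak p.\tag{8}$$
The coefficient of $t^r$ in either logarithmic derivative of $\exp(\sum_r Y_rt^r)$ is $rY_r$ plus a Lie polynomial in $Y_1,\dots,Y_{r-1}$. So each logarithmic derivative is a polynomial bijection, with polynomial inverse, from $\hat G(\Psi)$ to its Lie algebra. Hence the same holds for $j_w:\hat G\to\mathfrak p$.

**Step 4: crossing one wall.** Let $v=wr_i$ and $\gamma=w\varepsilon_i$. We claim that
$$R_\gamma:=j_v\circ\hat\nu_{w,v}\circ j_w^{-1}:\mathfrak p\to\mathfrak p$$
depends only on $\gamma$.

Put $\Theta=\Delta_w\setminus\{\gamma\}$. The weight spaces of weights $0,\pm\gamma$ form a subalgebra that normalizes the subalgebras defined by $\Theta$ and by $-\Theta$. Let $j=j_w(M)$, and write
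$$M_+=u_+n_0,\qquad M_-=b_0u_-,\qquad u_\pm\in\hat G(\pm\Theta),\quad n_0\in\hat G(\{\gamma\}),\quad b_0\in\hat G(\{0,-\gamma\}).$$
Taking components of weights $\gamma$, $0$ and $-\gamma$ in (8) gives
$$n_0^{-1}Dn_0=j^{(\gamma)},\qquad(Db_0)b_0^{-1}=j^{(0)}+j^{(-\gamma)} .$$
So $n_0$ and $b_0$ are determined by $j$ and $\gamma$. The same is then true of the conjugating element $a=n_0(1)$, and of the factorization
$$a^{-1}n_0b_0a=n_1b_1,\qquad n_1\in\hat G(\{-\gamma\}),\quad b_1\in\hat G(\{0,\gamma\}).$$

The $\hat G(\Delta_v)$-factor of $a^{-1}Ma$ is $M'_+=a^{-1}u_+a\,n_1$. Since $Da=0$, the second formula in (8) gives
$$R_\gamma(j)=\operatorname{Ad}\big((M'_+)^{-1}a^{-1}M_+\big)\,j=\operatorname{Ad}\big(n_1^{-1}a^{-1}n_0\big)\,j.\tag{9}$$
The factor $u_+$ has cancelled, which proves the claim.

If $\mathfrak l_\gamma=\mathfrak l_{-\gamma}=0$, then $n_0=a=n_1=1$, so $R_\gamma=\mathrm{id}$. This covers all but finitely many $\gamma$.

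**Step 5: the relations.** Let $\beta,\gamma$ be real roots with $(\beta,\gamma)\in\{0,-1\}$. Their reflections generate a finite group, which is conjugate into a finite standard parabolic subgroup of $\tilde W$. After conjugating, $\beta$ and $\gamma$ lie in the simply laced finite root system of that subgroup. They form a base of its intersection with their plane, and such a base extends to a base of the finite root system [Bou, VI, §1.7].

Hence $\beta=w\varepsilon_i$ and $\gamma=w\varepsilon_{i'}$ for some $w,i,i'$. The braid relation for $\hat\nu$ starting at $w$ now gives (6). Moreover, $R(g)=j_1\hat\nu_gj_1^{-1}\ne\mathrm{id}$.

**Step 6: nilpotence.** The construction commutes with passing from $\mathfrak l$ to $\mathfrak l/\mathfrak l^r$. By (9), the class of $R_\gamma(j)-j$ modulo $\mathfrak l^{r+1}[t]$ therefore depends only on $j$ modulo $\mathfrak l^r[t]$. In linear coordinates $x_1,\dots,x_d$ on $\mathfrak p$ adapted to this filtration, every $R_\gamma$ has the form
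$$x_k\mapsto x_k+f_{\gamma,k}(x_1,\dots,x_{k-1}).$$

Only finitely many $f_{\gamma,k}$ are nonzero. Give the variables increasing positive integer degrees so that each $f_{\gamma,k}$ has smaller degree than $x_k$. The group $\Gamma$ generated by the $R_\gamma$ then acts faithfully, by unitriangular rational matrices, on the polynomials of degree at most $\deg x_d$. So $\Gamma$ is finitely generated, torsion-free and nilpotent. ∎

## 6. Finite quotients

**Lemma 11.** *Let $(R_\gamma)$ be a Yang–Baxter family, and let $\Phi$ be a finite set of real roots outside which $R_\gamma=1$. For every sufficiently large $n$, there is a Yang–Baxter family $(R'_\gamma)$ in the same group that agrees with $(R_\gamma)$ on $\Phi$ and depends only on $\gamma\bmod n\Lambda$.*

*Proof.* Put $\Phi'=\Phi\cup(\Phi+\Phi)\cup(\Phi-\Phi)$. Take $n$ so large that $\Phi'$ injects into $\Lambda/n\Lambda$ and $n>1+|(\beta,\gamma)|$ for all $\beta,\gamma\in\Phi$. Put $R'_\gamma=R_{\gamma_0}$ if $\gamma$ is congruent to some $\gamma_0\in\Phi$, and $R'_\gamma=1$ otherwise. Then $R'$ and $R$ agree on all real roots in $\Phi'$.

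Suppose $(\beta,\gamma)=0$. The relation is trivial unless both roots are congruent to elements of $\Phi$. In that case those elements are orthogonal, by the choice of $n$, and (6) applies to them.

Suppose $(\beta,\gamma)=-1$. The relation is trivial unless at least two of $\beta,\gamma,\beta+\gamma$ are congruent to elements of $\Phi$. Those two elements have the same inner product, $\pm1$, as the roots they represent. So their sum or difference, as appropriate, is a real root representing the third. We obtain real roots $\beta_0,\gamma_0,\beta_0+\gamma_0\in\Phi'$, congruent to $\beta,\gamma,\beta+\gamma$, with $(\beta_0,\gamma_0)=-1$. Relation (6) for them is the required relation. ∎

**Proof of Theorem 1.** (b) Let $1\ne g\in PA$. By Theorem 9, $\mu_g\ne\mathrm{id}$. Apply Theorem 10 to $\iota(g)$. Then $h\mapsto R(\iota(h))^{-1}$ is a homomorphism from $PA$ to a torsion-free nilpotent group $\Gamma$, and it does not kill $g$.

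(a) Let $A(p)$ be the kernel of $A\to\tilde W\to GL(\Lambda/p\Lambda)$. It has finite index in $A$, and its image in $GL(\Lambda/n\Lambda)$ is a $p$-group whenever $n$ is a power of $p$. Let $1\ne g\in A(p)$. If $\bar g\ne1$, then $g$ survives in one of these images.

Suppose $\bar g=1$, and take $\Gamma$ and $(R_\gamma)$ as in (b). A finitely generated torsion-free nilpotent group is residually a finite $p$-group [Gr]. So we may replace $\Gamma$ by a finite $p$-group $\Pi$, keeping $R(\iota(g))\ne1$.

Fix a word for $\iota(g)$. Choose $\Phi$ as in Lemma 11, large enough to contain every root used in computing $R(\iota(g))$ from this word. Apply the lemma with $n$ a large power of $p$. Then $R'(\iota(g))=R(\iota(g))\ne1$.

Let $W_n$ be the image of $\tilde W$ in $GL(\Lambda/n\Lambda)$. By Lemma 11, the rule
$$(w,x)\cdot\tilde\sigma_i=(wr_i,\ R'_{w\varepsilon_i}\,x)$$
defines a right action of $\tilde A$ on the finite set $W_n\times\Pi$. The element $\iota(g)$ moves $(1,1)$. The action factors through the wreath product $\Pi^{W_n}\rtimes W_n$. Both $\Pi^{W_n}$ and the image of $A(p)$ in $W_n$ are $p$-groups. So the image of $A(p)$ in the wreath product is a finite $p$-group in which $g$ survives. ∎

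**Proof of Corollary 2.** A finitely generated residually finite group is sofic, is Hopfian (Mal'cev), and has residually finite automorphism group (Baumslag). Residually torsion-free nilpotent groups are bi-orderable. The virtual braid group on $n$ strands has a finite-index subgroup that is an Artin group of finite rank [BB].

For separability, it suffices to treat $A_T=\langle\sigma_t:t\in T\rangle$ with $T\subseteq S$. Adjoin a generator $z$ with label $2$ to $T$ and label $\infty$ to $S\setminus T$. The resulting Artin group is the HNN extension of $A$ whose stable letter $z$ centralizes $A_T$. If $g\in A\setminus A_T$, then $[g,z]\ne1$ by Britton's lemma. By Theorem 1, $[g,z]$ survives in a finite quotient. In that quotient the image of $g$ lies outside the image of $A_T$. ∎
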